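# Asymptotically Exact Energy and Spin Polarization of a Two-Dimensional Electron Gas at Finite Skyrmion Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the many-body ground-state energy of the lowest-Landau-level Coulomb gas through order $|1-\nu|^{3/2}$, in the infinite plane and at weak Zeeman coupling $g$. No mean-field approximation, field theory or lattice structure is assumed. The coefficient is a strictly positive function of $g/|1-\nu|^{3/2}$, given by a minimization over holomorphic spin textures, and its derivative gives the spin polarization $P$. We also prove that $1-P$ lies between constant multiples of $\min\{1,|1-\nu|g^{-2/3}\}$ throughout a neighborhood of $\nu=1$, $g=0$.

PACS number 73.43.-f

A two-dimensional electron gas with one electron per flux quantum, that is, with filling factor $\nu=1$, is a ferromagnet. In the nonlinear $\sigma$ model description of this state, added charge enters as skyrmions [1]. The gradient energy is minimized by holomorphic spin textures [2], for which it equals $\epsilon_0=\sqrt{\pi/32}$ per charge. (Energies, including the Zeeman splitting $g$, are in units of $e^2/\ell$, where $\ell$ is the magnetic length.) Each skyrmion reverses several spins, and the measured polarization falls rapidly on both sides of $\nu=1$ [3].

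Brey, Fertig, Côté and MacDonald [4] accounted for this behavior by solving the Hartree-Fock equations for two skyrmion lattices, of which the square one usually had the lower energy. Later studies compared further lattices [5] and found that skyrmions pair at very small $g$ [6]. Within the $\sigma$ model, Kovrizhin, Douçot and Moessner minimized the Coulomb energy over periodic holomorphic textures [7]. Bömerich, Heinen and Rosch found numerically that the magnetization of competing crystals scales with $|1-\nu|g^{-2/3}$ [8]. These calculations start from a mean-field or classical energy. Holomorphic textures give exact eigenstates for a hard-core interaction [9], and rigorous Coulomb energy bounds have been obtained at fixed fractional fillings of a polarized level [10]. In this Letter we derive the scaling law, together with an exact variational formula for the scaling function, from the many-body Coulomb Hamiltonian.

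Our main result is expressed through a classical problem. Points of the plane are complex numbers $z$ in units of $\sqrt2\,\ell$, so that $d\mu=d^2z/\pi$ counts flux quanta. A *texture* is a random holomorphic map $w$ from the plane to the Riemann sphere whose law is translation invariant. A holomorphic crystal with a randomly placed origin is an example. (Stationary laws are used similarly for vortex lattices in Ref. [11].) The spin direction $\mathbf m$ and topological charge density $\kappa$ are

$$m_1+im_2=\frac{2w}{1+|w|^2},\qquad m_3=\frac{1-|w|^2}{1+|w|^2},\qquad \kappa=\frac{|w'|^2}{(1+|w|^2)^2}=\frac{|\nabla\mathbf m|^2}{8}.\tag{1}$$

For a wave vector $k$ put $x=|k|^2/4$. The Coulomb energy per flux quantum of a stationary field $u$ with spectral measure $S_u$ is

$$\|u\|_C^2=\frac1{\sqrt8}\int\frac{dS_u}{\sqrt x}=\frac1{\sqrt{8\pi}}\int_0^\infty \mathbb E\,\big|e^{t\partial\bar\partial/2}u\big|^2\,\frac{dt}{\sqrt t}.\tag{2}$$

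The second form applies to any integrable $u$. Define the concave function

$$F(\gamma)=\inf_{\mathbb E\kappa=1}\Big\{\|\kappa-1\|_C^2+\gamma\,\mathbb E\,\frac{1-m_3}{2}\Big\},\tag{3}$$

where the infimum is over textures. Let $\delta=|1-\nu|$. Let $\epsilon$ be the exact ground-state energy per flux quantum, less $\nu$ times the energy per electron at $\nu=1$, as made precise in Eq. (7). We prove two statements.

**(A)** *Let $\delta\to0$ with $g/\delta^{3/2}\to\gamma\in[0,\infty)$. Then*

$$\epsilon=\epsilon_0\delta+F(\gamma)\,\delta^{3/2}+o(\delta^{3/2}).\tag{4}$$

*The infimum in (3) is attained and is strictly positive. Every sequence of ground states has a subsequence whose spin density, averaged on the scale $\delta^{-1/2}$, converges in all moments to a minimizing texture. At every $\gamma>0$ where $F$ is differentiable, hence at all but countably many,*

$$P\to1-2F'(\gamma).\tag{5}$$

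**(B)** *There are constants $c,C>0$ such that, for all sufficiently small $\delta>0$ and $g\ge0$, whatever their ratio, every ground state satisfies*

$$c\le\frac{\epsilon-\epsilon_0\delta}{\delta\,(\delta^{1/2}+g^{1/3})}\le C,\qquad c\le\frac{1-P}{\min\{1,\ \delta g^{-2/3}\}}\le C.\tag{6}$$

The proof has three parts: an energy inequality valid for all states, the extraction of a texture from low-energy states, and the construction of a state from a texture. Constants $c,C$ may change from line to line.

We work in the lowest Landau level of the infinite plane. Let $|z,j\rangle$, $j\ge0$, be the angular momentum orbitals centered at $z$. Write $|z\rangle=|z,0\rangle$, so that $\langle z|\varphi\rangle=e^{-|z|^2/2}\varphi(z)$ for an analytic wave function $\varphi$. Let $\boldsymbol\sigma_j(z)$ be twice the spin in $|z,j\rangle$, and let $h_j(z)$ be one minus its occupation. At fixed $z$ the $h_j$ commute and have eigenvalues $0,\pm1$. The physical spin and hole densities are $\boldsymbol\sigma_0$ and $h_0$.

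A *state* $\omega$ is a gauge-invariant state of the fermion algebra that is invariant under magnetic translations and has $\omega(h_0)=1-\nu$. Crystals are included by averaging over their position. Let $S$ be the spectral measure of $h_0-\omega(h_0)$ in $\omega$, and let $n_\downarrow$ be the number of reversed spins per flux quantum. With a neutralizing background,

$$\epsilon=\min_\omega\big[\epsilon_C(\omega)+g\,n_\downarrow\big],\qquad \epsilon_C=\frac1{\sqrt8}\int\frac{dS}{\sqrt x},\qquad P=1-\frac{2n_\downarrow}{\nu}.\tag{7}$$

Thus $\epsilon/\delta$ is the energy per quasiparticle of Ref. [4]. The minimum exists because the states form a weak-* compact set on which $\epsilon_C$, written as in (2), is lower semicontinuous. Particle-hole conjugation with spin reversal maps $\nu=1-\delta$ to $\nu=1+\delta$, preserves $\epsilon_C$, and adds $\delta$ to $n_\downarrow$. This affects neither (A) nor (B), so we take $\nu=1-\delta$.

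We begin with the energy inequality. It is a Landau-level analog of the Fefferman-de la Llave decomposition into balls [12], and it uses the fact that $Q_M=\sum_{j\le M}h_j(0)$ is an integer. Since $Q_M$ and $Q_{M+1}$ differ by at most one,

$$X_M=\omega\big(Q_M(Q_M-1)\big)\ge0,\qquad Y_M=\omega(Q_MQ_{M+1})\ge0 .$$

The usual form factors give $h_j=L_j(-\partial\bar\partial)h_0$, where $L_j$ is a Laguerre polynomial. With $\Lambda_M=\sum_{j\le M}L_j=L^{(1)}_M$, it follows that

$$\omega(Q_M)=\delta(M+1),\qquad \omega(Q_MQ_N)=\delta^2\Lambda_M(0)\Lambda_N(0)+\int\Lambda_M(x)\Lambda_N(x)\,dS.\tag{8}$$

We claim that for every state and every $0<\beta\le1$,

$$\epsilon_C-\epsilon_0\delta\ \ge\ \frac1{\sqrt8}\int U_\beta\,dS+c\sum_{M+1\le1/\beta}\frac{X_M+Y_M}{(M+1)^{5/2}}-C\Big(\frac{\delta^2}{\sqrt\beta}+\delta\beta\Big),\tag{9}$$

where

$$U_\beta(x)=\frac1\pi\int_0^\beta\Big(\frac1{x+y}-\frac1{x+\beta}\Big)\frac{dy}{\sqrt y}\ \ge0 .$$

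To prove this, fix $y>0$ and set

$$f_M=y\int_0^\infty e^{-yt}\Big(\frac t{1+t}\Big)^{M+1}dt,\qquad M\ge-1.\tag{10}$$

This sequence decreases from $f_{-1}=1$ to zero. Integration by parts and the Laguerre recurrence give, with $\Lambda_{-1}=0$,

$$f_{M+1}+f_{M-1}=\Big(2+\frac y{M+1}\Big)f_M,\qquad \Lambda_{M+1}+\Lambda_{M-1}=\Big(2-\frac x{M+1}\Big)\Lambda_M .$$

Therefore $W_M=\Lambda_{M+1}f_M-\Lambda_Mf_{M+1}$ satisfies $W_{-1}=1$ and $W_{M-1}-W_M=(x+y)\Lambda_Mf_M/(M+1)$. Multiplying by $W_{M-1}+W_M$ and summing, we obtain

$$\frac{1-W_N^2}{x+y}=\sum_{M=0}^Na_M\Lambda_M^2+\sum_{M=0}^{N-1}b_M\Lambda_M\Lambda_{M+1}+\frac{f_N^2}{N+1}\Lambda_N\Lambda_{N+1},\tag{11}$$

$$a_M=\frac{f_M(f_{M-1}-f_{M+1})}{M+1}>0,\qquad b_M=\frac{f_M^2}{M+1}-\frac{f_{M+1}^2}{M+2}>0 .$$

Integrate (11) against $S$ plus a point mass $\delta^2$ at $x=0$. By (8), each term on the right has a nonnegative integral. We drop $W_N^2$ and the last term, and let $N\to\infty$. The sum $\sum(M+1)a_M$ telescopes to $f_0$, so

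$$\int\frac{dS}{x+y}\ \ge\ \delta f_0(y)-\frac{\delta^2}y+\sum_M(a_MX_M+b_MY_M).\tag{12}$$

Now apply (12) under the integral in

$$x^{-1/2}=U_\beta(x)+\frac1\pi\int_0^\infty\frac{y^{-1/2}\,dy}{x+\max(y,\beta)} .$$

From $f_0=\int_0^\infty e^{-yt}(1+t)^{-2}dt$ we get $\pi^{-1}\int_0^\infty y^{-1/2}f_0\,dy=\sqrt\pi/2=\sqrt8\,\epsilon_0$ and $0\le1-f_0\le C\sqrt y$. These give the term $\epsilon_0\delta$ and the error $\delta\beta$. The term $\delta^2/y$ gives the other error. For $1\le y(M+1)\le2$, the range $M+1\le t\le2(M+1)$ in (10) shows that $f_M\ge c$ and $f_{M-1}-f_{M+1}\ge c/(M+1)$. Hence $a_M,b_M\ge c(M+1)^{-2}$ for these $y$, and integrating over them proves (9).

We next extract a texture. Consider states with $\delta\to0$ and $\epsilon_C\le\epsilon_0\delta+C\delta^{3/2}$. Taking $\beta=\delta$ in (9) gives

$$\sum_{M+1\le1/\delta}(M+1)^{-5/2}(X_M+Y_M)\le C\delta^{3/2}.\tag{13}$$

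In particular, $h_0$ and $h_1$ are nonzero with probability $O(\delta)$, and $h_0=-1$ has probability $X_0/2=O(\delta^{3/2})$.

For continuous, compactly supported vector fields $\mathbf f$ define

$$\hat m(\mathbf f)=\delta\int\mathbf f(\sqrt\delta\,z)\cdot\boldsymbol\sigma_0(z)\,d\mu .$$

Its norm is at most $\int|\mathbf f|\,d\mu$. Its commutator with a normalized annihilation operator has norm at most $\delta\sup|\mathbf f|$. The $\hat m(\mathbf f)$ therefore commute up to $O(\delta)$ with any bounded operator on two orbitals, and with one another.

Modulo sequences tending to zero in norm, these operators generate a commutative C\*-algebra. By the norm bound, its characters belong to the weak-* compact metrizable space $\Omega$ of fields with $|\mathbf m|\le1$. Each continuous function $\Phi$ on $\Omega$ is thus represented by a sequence of operators $\hat\Phi$. Along a subsequence, $\omega(\hat\Phi)\to\mathbb E\Phi$ for a translation-invariant probability measure $\mathbb P$ on $\Omega$. In particular $n_\downarrow\to\mathbb E(1-m_3)/2$. We show in four steps that $\mathbb P$ is a texture and that, along a further subsequence,

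$$\mathbb E\kappa=1,\qquad \liminf\ \delta^{-3/2}(\epsilon_C-\epsilon_0\delta)\ \ge\ \|\kappa-1\|_C^2.\tag{14}$$

(i) *The field has unit length.* In any weak-* limit of the states, every $h_0(z)$ annihilates the cyclic vector. The derivatives of $|z\rangle\langle z|$ span all the operators $|0,i\rangle\langle0,j|$. Hence, for orthonormal orbitals $u,v$, this vector has occupations $N_u=N_v=1$ and is annihilated by $E_{vu}=\sum_sc^\dagger_{vs}c_{us}$. The identity

$$\boldsymbol\sigma_u\cdot\boldsymbol\sigma_v=2N_u-N_uN_v-2E_{uv}E_{vu}$$

shows that $u$ and $v$ form a triplet with probability tending to one. Thus $G(z)=\omega(\boldsymbol\sigma_0(z)\cdot\boldsymbol\sigma_0(0))$ obeys $\limsup|G(z)-1|\le Ce^{-|z|^2/2}$ at fixed $z$.

To reach distances of order $\delta^{-1/2}$ we use the exact relation

$$\bar\partial\boldsymbol\sigma_0(z)=\mathbf B(z)\equiv\sum_{s,s'}c^\dagger_{1s}(z)\,\boldsymbol\sigma_{ss'}\,c_{0s'}(z).\tag{15}$$

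Let $\Pi$ project onto $h_0(z)^2+h_1(z)^2\ne0$. Then $\omega(\Pi)=O(\delta)$ and $\mathbf B=\Pi\mathbf B+(1-\Pi)\mathbf B\Pi$, and likewise for $\mathbf B^\dagger$. Commuting $\Pi$ past $\boldsymbol\sigma_0(0)$ and using the Schwarz inequality gives

$$|\nabla G(z)|\le C\sqrt\delta+C(1+|z|)e^{-|z|^2/2}.$$

Integrating outward from a large fixed radius, we find $\limsup|G(\zeta/\sqrt\delta)-1|\le C|\zeta|$ for $\zeta\neq0$. The average of $\mathbf m$ over a disk of radius $r$ therefore has mean square at least $1-Cr$. Letting $r\to0$ gives $|\mathbf m|=1$ almost surely.

(ii) *The field is holomorphic.* Consider orbitals $0$ and $1$ at the origin. Let $|t_i\rangle$, $i=1,2,3$, be their triplet states, and let $|d\rangle$ have orbital $0$ empty and orbital $1$ full. Put $A_i=|t_1\rangle\langle t_i|$ and $A_4=\delta^{-1/2}|t_1\rangle\langle d|$, and let $\chi$ project onto $h_0=1$. Along a subsequence,

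$$R_{ab}(\Phi)=\lim\omega(A_b^\dagger\hat\Phi A_a),\qquad H(\Phi)=\lim\delta^{-1}\omega(\chi\hat\Phi\chi)$$

define a positive $4\times4$ matrix-valued measure and a probability measure on $\Omega$. For polynomial $\Phi$, the $O(\delta)$ commutator bound lets us move $\hat\Phi$ past the two-orbital operators in these limits. Since $|d\rangle\langle d|\le\chi$, this gives $R_{44}\le H$. It also gives

$$\delta^{-1}\omega(h_0\hat\Phi)\to H(\Phi),\qquad \delta^{-1/2}\omega(\mathbf B\hat\Phi)\to\sum_{i=1}^3\langle d|\mathbf B|t_i\rangle R_{i4}(\Phi).\tag{16}$$

Two parts of $\mathbf B$ drop out of the second limit. The part acting on two electrons in orbital $0$, with orbital $1$ empty, contributes $O(\delta^{3/4})$ to $\omega(\mathbf B\hat\Phi)$. The part acting within the one- and three-electron sectors contributes $O(\delta)$.

The triplet block of $R$ has trace $\mathbb P$. By positivity, this block and the $R_{i4}$ are absolutely continuous with respect to $\mathbb P$. Let $r_{ab}$ be the density of the absolutely continuous part of $R$. Translate the local operators to $\zeta/\sqrt\delta$, integrate against a test function of $\zeta$, and use (15) and (16). This identifies $\mathbf m$ with the spin-one expectation value in the triplet block of $r$. It also identifies the distributional derivative $\bar\partial\mathbf m$ with $\sum_i\langle d|\mathbf B|t_i\rangle r_{i4}$.

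Because $|\mathbf m|=1$, the triplet block is the projector onto the state $|\mathbf m\rangle$ fully polarized along $\mathbf m$. Positivity then forces $(r_{i4})=\alpha|\mathbf m\rangle$ with $|\alpha|^2\le r_{44}$. Evaluating (15) on $|\!\uparrow\uparrow\rangle$ shows that, up to a phase, $\langle d|\mathbf B|\mathbf m\rangle=\mathbf e_1+i\mathbf e_2$, where $(\mathbf e_1,\mathbf e_2,\mathbf m)$ is a right-handed orthonormal frame. Hence

$$\bar\partial\mathbf m=\alpha(\mathbf e_1+i\mathbf e_2),\qquad \mathbb E|\alpha|^2\le1 .$$

Thus $\mathbf m\in H^1_{\rm loc}$, with $\mathbf m\times\partial_1\mathbf m=\partial_2\mathbf m$ and $\mathbf m\times\partial_2\mathbf m=-\partial_1\mathbf m$. It follows that $\nabla\cdot(\mathbf m\times\nabla\mathbf m)=0$, so $\mathbf m$ is weakly harmonic. Weakly harmonic $H^1$ maps from a planar domain to a sphere are smooth [13]. The first-order equations then say that $w$ is holomorphic. Moreover $\kappa=|\alpha|^2$, so $\kappa\,\mathbb P\le H$.

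(iii) *All the charge is topological.* For $i\ne j$ we have $\boldsymbol\sigma_i(0)\cdot\boldsymbol\sigma_j(0)\le1-h_j^2$. Since $h_j=Q_j-Q_{j-1}$,

$$\omega(h_j^2)\ge\delta(2j+1)-2Y_{j-1}.$$

Fix $0<t'<t<1/4$, and average over $\delta i\le t'$ and $t\le\delta j\le2t$. By (13), the average of $Y_{j-1}$ is at most $Ct^{3/2}$. Orbital $j$ is concentrated at $|z|^2=j+O(\sqrt j)$. The two averaged spins therefore differ by $o(1)$ in norm from the averages of $\hat m$ over the disk $|\zeta|^2\le t'$ and the annulus $t\le|\zeta|^2\le2t$. Letting $\delta\to0$ and then $t'\to0$ gives

$$3t-Ct^{3/2}\le\tfrac12\big\langle\mathbb E|\mathbf m(\zeta)-\mathbf m(0)|^2\big\rangle_{\rm annulus}\le\tfrac14\cdot\tfrac{3t}2\,\mathbb E|\nabla\mathbf m|^2=3t\,\mathbb E\kappa .$$

Letting $t\to0$ yields $\mathbb E\kappa\ge1$. Since $\kappa\,\mathbb P\le H$ and $H$ has mass one, $H=\kappa\,\mathbb P$.

(iv) *The Coulomb energy passes to the limit.* For a Gaussian $f$ let $\hat q=\int f(\sqrt\delta z)(h_0-\delta)\,d\mu$ and $q=\int f(\kappa-1)\,d\mu$. By (16) and step (iii), $\omega(\hat q\hat\Phi)\to\mathbb E(q\Phi)$ for polynomial $\Phi$. The Schwarz inequality gives $\mathbb Eq^2\le\liminf\omega(\hat q^2)$, that is,

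$$\int e^{-tx}dS_{\kappa-1}\le\liminf\ \delta^{-2}\!\int e^{-tx/\delta}dS\qquad(t>0).$$

For any $b>0$, $U_b$ is a positive superposition of the functions $e^{-tx}$, and $U_{b\delta}(x)=\delta^{-1/2}U_b(x/\delta)$. Use (9) with $\beta=b\delta$, together with Fatou's lemma. The lower limit in (14) is then at least $8^{-1/2}\int U_b\,dS_{\kappa-1}-Cb^{-1/2}$. Since $U_b$ increases to $x^{-1/2}$ as $b\to\infty$, (14) follows.

We turn to the upper bound. Take any texture with $\mathbb E\kappa=\delta\le1/4$ and finite Coulomb energy. It may contain arbitrarily small skyrmions, so we introduce a local length $\varrho(z)$, the largest radius of a disk about $z$ with $\int\kappa\,d\mu\le\frac12$. Put

$$\xi=\mathbb E\varrho^{-3},\qquad \eta=\mathbb E\min(\varrho^{-2},\varrho^{-4})\le\xi .$$

We shall prove, for $g\le1$ and $0<\theta\le1$, that

$$\epsilon\le\epsilon_0\delta+(1+\theta)\|\kappa-\delta\|_C^2+g\,\mathbb E\frac{1-m_3}2+g\delta+\frac C\theta\,\eta^{1/3}\xi^{2/3}.\tag{17}$$

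Two properties of $\varrho$ are needed. First, let $V_t$ be the variance of the charge in a disk of radius $t$. For $\delta t^2\le\frac14$, Chebyshev's inequality bounds the probability of $\varrho<t$ by $16V_t$. By scaling in Fourier space, $\int_0^\infty t^{-4}V_t\,dt$ is a constant multiple of $\|\kappa-\delta\|_C^2$. Hence

$$\xi\le C\big(\|\kappa-\delta\|_C^2+\delta^{3/2}\big).\tag{18}$$

Second, Dufresnoy's lemma [14] states that if a disk of radius $r$ carries charge $s<1$, then $\kappa\le s/[(1-s)r^2]$ at its center. Thus $\kappa\le4/\varrho(z)^2$ within distance $\varrho(z)/2$ of $z$. After a rotation of the sphere that makes $w(z)=0$, Cauchy's estimates give $|\nabla^j\mathbf m|\le C_j\varrho(z)^{-j}$ within distance $c\varrho(z)$. Since $\mathbf m$ is bounded, its Taylor remainder of order $j$ about $z$ is at most $C_j(|z'-z|/\varrho(z))^j$ at *every* point $z'$.

For a matrix field $f$ let $T_f=\int|z\rangle\langle z|\otimes f(z)\,d\mu$. Set

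$$p=\tfrac12(1+\mathbf m\cdot\boldsymbol\sigma),\qquad T=T_p,\qquad \Gamma=3T^2-2T^3 .$$

This is McWeeny's purification [15] of $T$, and $T^2\le\Gamma\le1-(1-T)^2$. Consider the quasi-free state with one-body density matrix $\Gamma$, averaged over the texture. Its hole density before averaging is $\rho(z)=1-\mathrm{tr}\langle z|\Gamma|z\rangle$, where tr acts on spin.

Let $\tau(A)=\mathbb E\,\mathrm{tr}\langle0|A|0\rangle$ be the trace per flux quantum [16], with associated norms $\|\cdot\|_r$. The map $f\mapsto T_f$ is completely positive and preserves the identity and the trace, so it contracts these norms. By Wick's theorem, the Coulomb energy is the Hartree term $\|\rho-\delta\|_C^2$ plus the exchange term

$$\epsilon_X=\frac1{\sqrt8}\int\frac{e^{-|u|^2}}{|u|}\Big[\tau(\Gamma-\Gamma^2)+\tfrac12\|\Gamma-\Gamma_u\|_2^2\Big]d\mu(u)\le C\tau(\Gamma-\Gamma^2)+\frac{\epsilon_0}4\|\nabla\Gamma\|_2^2 .$$

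Here $\Gamma_u$ is the magnetic translate of $\Gamma$, and $\nabla$ differentiates with respect to $u$.

We estimate the exchange term first. With $\tilde p=p-p(0)$ we have $T-T^2=T_{\tilde p^2}-T_{\tilde p}^2$ and $|\tilde p(z)|\le C|z|/\varrho(0)$. The Gaussian decay of $\langle z|z'\rangle$ gives $\|(T-T^2)|0\rangle\|\le C\min(1,\varrho(0)^{-2})$. Therefore

$$\tau(\Gamma-\Gamma^2)\le4\|T-T^2\|_2^2\le C\eta,\qquad \|T-T^2\|_3\le C\eta^{1/3}.$$

In the spectral representation of $T$, $\nabla\Gamma$ is $\nabla T$ multiplied by the divided difference $3(s+t)-2(s^2+st+t^2)$. This polynomial equals $0$ or $1$ at the corners of $[0,1]^2$, so its square is at most $1+C[s(1-s)+t(1-t)]$ on that square. Hölder's inequality gives

$$\|\nabla\Gamma\|_2^2\le\|\nabla T\|_2^2+C\|T-T^2\|_3\|\nabla T\|_3^2 .$$

By contraction, $\|\nabla T\|_2^2\le\mathbb E\,\mathrm{tr}|\nabla p|^2=4\delta$ and $\|\nabla T\|_3^3\le C\xi$. Hence

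$$\epsilon_X\le\epsilon_0\delta+C\eta^{1/3}\xi^{2/3}.\tag{19}$$

For the Zeeman term we use $|\Gamma-T|\le T-T^2$ and

$$\tau(T-T^2)=\tfrac12\int\mathbb E\,\mathrm{tr}\,[p(u)-p(0)]^2e^{-|u|^2}d\mu\le\delta .$$

These give $n_\downarrow\le\mathbb E(1-m_3)/2+\delta$.

For the Hartree term, taking the spin trace gives

$$\rho(0)=\frac i2\iiint\langle0|z_1\rangle\langle z_1|z_2\rangle\langle z_2|z_3\rangle\langle z_3|0\rangle\ \mathbf m(z_1)\cdot[\mathbf m(z_2)\times\mathbf m(z_3)]\,d\mu^3 .$$

The Taylor expansion of the triple product begins with $4\kappa(0)\,\mathrm{Im}(\bar z_1z_2+\bar z_2z_3+\bar z_3z_1)$. For $i<j$, the kernel integrates $\bar z_iz_j$ to $1$ and $z_i\bar z_j$ to $0$. This term therefore contributes exactly $\kappa(0)$. Cubic terms vanish by parity, and the remainder is at most $C\varrho^{-4}$. Also $|\rho|\le\frac15$, because $\|\Gamma-T\|\le\frac1{10}$. Using this bound where $\varrho<1$, we obtain

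$$\mathbb E|\rho-\kappa|\le C\eta.\tag{20}$$

A small error in the sense of (20) can still have infinite Coulomb energy, and we must screen it. Let $h=\rho-\delta$, so that $|h|\le\frac12$. We claim that for any $A>0$ there is a stationary field $v$, determined by the texture, such that

$$|v|\le\tfrac12,\qquad \|h-v\|_C^2+A\,\mathbb E|v|\le\|\kappa-\delta\|_C^2+A\,\mathbb E|\rho-\kappa|.\tag{21}$$

The argument is the maximum principle familiar from obstacle problems. Let $D$ be the Fourier multiplier $\sqrt{8x}$, the inverse of the Coulomb kernel. For $a>0$ define a bounded, coercive operator $V_a$ by

$$V_a^{-1}=a+a^{-1}(1-\mathcal K),\qquad \mathcal K=(1+aD)^{-1}.$$

The operator $\mathcal K$ is convolution with a probability density, since it is a mixture of Poisson kernels. Minimize the convex functional $\mathbb E(uV_au)+A\,\mathbb E|h-u|$ over real square-integrable stationary $u$, and put $v=h-u$. The optimality condition is $2V_au=As$, where $|s|\le1$ and $s=\operatorname{sgn}v$ wherever $v\ne0$. Thus

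$$u=\tfrac A2\big[as+a^{-1}(s-\mathcal Ks)\big]$$

has the sign of $v$ wherever $v\neq0$. This implies $|v|\le|h|$.

Now compare the minimum with the value at a Gaussian smoothing of $\kappa-\delta$, using $(a'+D)^{-1}\le V_a\le D^{-1}+a$ for $a\le a'$. Take a weak limit of $v$ as $a\to0$, let $a'\to0$, and remove the smoothing with a second weak limit. Smoothing decreases the Coulomb norm and converges in $L^1$, so lower semicontinuity gives (21).

To put this screening charge into the state, let $v_\pm$ be the positive and negative parts of $v$, and set

$$\Gamma'=\Gamma+(1-T)T_{\phi_+}(1-T)-T\,T_{\phi_-}T,$$

$$\phi_+=\frac{v_+}{\mathrm{tr}\langle z|(1-T)^2|z\rangle},\qquad \phi_-=\frac{v_-}{\mathrm{tr}\langle z|T^2|z\rangle}.$$

Both denominators are at least $\frac12$, because $\mathrm{tr}\langle z|T|z\rangle=1$. Hence $0\le\phi_\pm\le1$ and $0\le\Gamma'\le1$. Moreover $\|\Gamma'-\Gamma\|_1\le\mathbb E|v|$, so the exchange and Zeeman energies change by at most $C\,\mathbb E|v|$.

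Since $\|\langle z|T|z'\rangle\|\le e^{-|z-z'|^2/4}$, and likewise for $1-T$, the added density has the form $\int v_u(z-u)\,d\mu(u)$. Here $\int v_u\,d\mu(u)=v$ and $|v_u|\le Ce^{-|u|^2/2}|v|$. For any stationary $f$, Eq. (2) gives $\|f(\cdot-u)-f\|_C^2\le C|u|\,\mathbb Ef^2$. The new hole density therefore satisfies

$$\|\rho'-\delta\|_C^2\le(1+\theta)\|h-v\|_C^2+C\theta^{-1}\mathbb E|v| .$$

In particular its mean is exactly $\delta$, so the state is admissible. Choosing $A=C/\theta$ and combining (19)–(21) proves (17).

One explicit texture gives a bound uniform in $\delta$ and $g$. Take a crystal of skyrmion pairs [6], $w=\lambda^2\wp(z)$. Here $\wp$ is the Weierstrass function of a square lattice with $2/\delta$ flux quanta per cell, and $\lambda\le\delta^{-1/2}$.

The behavior $\wp\sim z^{-2}$ and scaling give $\kappa\le C\lambda^{-2}$ and $\mathbb E(1-m_3)\le C\delta\lambda^2$. Each cell has charge two, and the periodic Coulomb kernel is at most $C$ divided by the distance on the torus. Hence $\|\kappa-\delta\|_C^2\le C\delta/\lambda$. In particular $F$ is finite. With $\lambda=\min(\delta^{-1/2},g^{-1/3})$, Eqs. (17) and (18) give

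$$\epsilon\le\epsilon_0\delta+C\delta\,(\delta^{1/2}+g^{1/3}).\tag{22}$$

We can now prove (A). Fix a finite-energy texture with $\mathbb E\kappa=1$ and local length $\varrho$, and apply (17) to $w(\sqrt\delta z)$. The Coulomb energy and $\xi$ scale as $\delta^{3/2}$. By (18) and dominated convergence,

$$\eta=\delta^{3/2}\,\mathbb E\big[\varrho^{-3}\min(\varrho/\sqrt\delta,\ \sqrt\delta/\varrho)\big]=o(\delta^{3/2}).$$

Letting $\delta\to0$, then $\theta\to0$, and optimizing over the texture gives $\limsup\delta^{-3/2}(\epsilon-\epsilon_0\delta)\le F(\gamma)$.

Ground states therefore satisfy the hypothesis of (14). That inequality, with $n_\downarrow\to\mathbb E(1-m_3)/2$, gives the opposite bound and shows that every limiting texture is a minimizer. For such a texture, $F(\gamma')\le F(\gamma)+(\gamma'-\gamma)\,\mathbb E(1-m_3)/2$ for all $\gamma'\ge0$, which proves (5). If $F(\gamma)$ vanished, a minimizer would have $\kappa\equiv1$. This contradicts the identity $\Delta\ln\kappa=-8\kappa$, which follows from (1) wherever $\kappa>0$.

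For (B) we need one more operator inequality,

$$Q_MQ_{M+1}\ge Q_M-N_{M+1,\downarrow},$$

where $N_{j,\downarrow}$ counts reversed spins in orbital $j$. It is immediate when $Q_M\le0$ or $Q_M\ge2$. When $Q_M=1$ it follows from $h_{M+1}\ge-N_{M+1,\downarrow}$. Thus $Y_M\ge\delta(M+1)-n_\downarrow$.

Put $K=1+n_\downarrow/\delta$, and suppose that $\delta K$ is below a small constant. Apply (9) with $\beta=(\delta/K)^{1/2}$, keeping only the terms with $2K\le M+1\le4K$, for which $Y_M\ge\delta K$. This gives

$$\epsilon_C-\epsilon_0\delta\ \ge\ \delta K^{-1/2}\big[c-C(\delta K)^{3/4}-C\delta^{1/2}\big]\ \ge\ \tfrac c2\,\delta K^{-1/2}.$$

Comparison with (22) shows that a ground state has either $\delta K\ge c$ or $K\ge c(\delta^{1/2}+g^{1/3})^{-2}$. For small $\delta$ and $g$, both cases imply $n_\downarrow\ge c\min\{1,\delta g^{-2/3}\}$.

Finally, (9) with $\beta=\delta^{2/3}$ gives

$$\epsilon-\epsilon_0\delta\ge g\,n_\downarrow-C\delta^{5/3}.$$

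For $g\ge\delta^{3/2}$, this and (22) give $n_\downarrow\le C\delta g^{-2/3}$. Together with the lower bound on $n_\downarrow$, it also gives $\epsilon-\epsilon_0\delta\ge c\delta g^{1/3}$. For $g<\delta^{3/2}$ we use $n_\downarrow\le1$, the monotonicity of $\epsilon$ in $g$, and (4) with $F(0)>0$. This proves (B).

In conclusion, the rapid depolarization found in Ref. [4] is, at weak Zeeman coupling, a property of every exact ground state near $\nu=1$. The number of reversed spins per added charge is of order $g^{-2/3}$ until the skyrmions overlap, and of order $1/\delta$ thereafter. Our upper bound uses only quasi-free states, so correlations beyond them contribute $o(\delta^{3/2})$ to the energy in the regime of (A). There the $\delta^{3/2}$ term is positive, unlike the Madelung energy of point charges, and the limiting charge density is never uniform on the scale of the skyrmion spacing.

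We have not evaluated $F$, estimated the size of the neighborhood in (B), or proved that the minimizers of (3) are periodic. To order $\delta^{3/2}$, however, the competition between the square crystal, other crystals and quantum liquids is decided entirely by the classical problem (3).

---

[1] S. L. Sondhi, A. Karlhede, S. A. Kivelson and E. H. Rezayi, Phys. Rev. B **47**, 16419 (1993).

[2] A. A. Belavin and A. M. Polyakov, JETP Lett. **22**, 245 (1975).

[3] S. E. Barrett *et al.*, Phys. Rev. Lett. **74**, 5112 (1995).

[4] L. Brey, H. A. Fertig, R. Côté and A. H. MacDonald, Phys. Rev. Lett. **75**, 2562 (1995).

[5] A. G. Green, I. I. Kogan and A. M. Tsvelik, Phys. Rev. B **54**, 16838 (1996); M. Rao, S. Sengupta and R. Shankar, cond-mat/9702193; R. Côté *et al.*, cond-mat/9702207; C. Timm, S. M. Girvin and H. A. Fertig, cond-mat/9804057.

[6] Yu. V. Nazarov and A. V. Khaetskii, cond-mat/9703159, who also obtained the $g^{-2/3}$ spin of a pair in the $\sigma$ model; D. Lilliehöök *et al.*, cond-mat/9704121.

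[7] D. L. Kovrizhin, B. Douçot and R. Moessner, arXiv:1207.4021.

[8] T. Bömerich, L. Heinen and A. Rosch, arXiv:2004.13684.

[9] A. H. MacDonald, H. A. Fertig and L. Brey, cond-mat/9510080; B. Douçot, D. L. Kovrizhin and R. Moessner, arXiv:1601.04645.

[10] Q. Gao and T. Wang, arXiv:2610.21317.

[11] E. Sandier and S. Serfaty, Commun. Math. Phys. **313**, 635 (2012).

[12] C. Fefferman and R. de la Llave, Rev. Mat. Iberoam. **2**, 119 (1986).

[13] F. Hélein, C. R. Acad. Sci. Paris Sér. I **311**, 519 (1990).

[14] W. K. Hayman, *Meromorphic Functions* (Oxford, 1964), Chap. 6; see also S. Yamashita, J. Inequal. Appl. **5**, 191 (2000).

[15] R. McWeeny, Rev. Mod. Phys. **32**, 335 (1960).

[16] J. Bellissard, A. van Elst and H. Schulz-Baldes, J. Math. Phys. **35**, 5373 (1994).
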